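\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{result}[thm]{Result}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\lie}{\mathbb{L}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Failure of $L^p$-estimates for the $\overline{\partial}$-equation on Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\geq 3$ we construct a smoothly bounded convex domain in $\mathbb{C}^n$, strongly
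convex except at one point, on which the $\overline{\partial}$-equation is not solvable in $L^p$
for any finite $p\geq 4(n-1)/(n-2)$. We also show that uniform estimates fail on every bounded
symmetric domain which is not a product of balls, and that the cluster value theorem fails for
the unit ball of a separable Banach space.
\end{abstract}
\maketitle

\section{Introduction}
Convex domains are the simplest pseudoconvex domains in $\cx^n$. At each boundary point they have
an affine holomorphic support function, so they carry explicit integral solution operators for the
$\dbar$-equation. It is natural to expect that on such domains H\"ormander's $L^2$-estimate
\cite{hor} has an analog in $L^p$. For smoothly bounded convex domains, this is Problem~6.3.2 of
the list \cite{list}. In this article we show that the answer is negative in every dimension
$n\geq3$.

Estimates in $L^p$ are known on strongly pseudoconvex domains (see \cite{kerzman, ovrelid}), and
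on convex domains of finite type (see \cite{cumenge, fischer}, and \cite{dff} for H\"older
estimates). In $\cx^2$, Polking \cite{polking} obtained them for $1<p<\infty$ on all smoothly
bounded convex domains. Without convexity, there are smooth pseudoconvex counterexamples, due to
Sibony \cite{sibony} for $p=\infty$ and to Forn\ae ss and Sibony \cite{fs} for $p>2$. Recently
Du \cite{du} has shown that bounded solutions may fail to exist even on pseudoconvex domains of
finite type.

Two other questions on convex domains turn out to be related to this one. Henkin and Leiterer
\cite{hl} asked whether uniform estimates for $\dbar$ hold on the classical symmetric domains, and
Sergeev conjectured that they fail on the domains of type IV, the {\em Lie balls}. We refer to
Dong, Li and Treuer \cite{dlt} for this question, and for sharp pointwise bounds on the canonical
solution. We prove Sergeev's conjecture, and answer the question for all bounded symmetric
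domains. The second question is the {\em cluster value problem} of \cite{acglm}, a weak form of
the corona problem for the unit ball of a Banach space. Positive answers are known for several
spaces (see \cite{acglm, jo}). We give what is, to our knowledge, the first counterexample.

Our method has some resemblance to the treatment of the Hartogs triangle by Chakrabarti and Shaw \cite{cs}.
They pull the problem back to a product domain by a map which collapses a part of the boundary,
so that the geometry is recorded in a singular Jacobian weight, and they detect irregularity by
means of a function orthogonal to all the regular ones. We use maps from products with a disc
factor, which collapse over {\em every} boundary point of the disc. Functions which live on
separate sets over the center of the disc then pile up over its boundary. An orthogonality
argument shows that no choice of solution can undo this, and for large $p$ the effect outweighs
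the vanishing of the Jacobian.

Some of the ingredients are borrowed. The coordinates of Section~\ref{sec-prod} are
those of a Siegel domain of the third kind \cite{ps}. Sums of peak functions over a separated
set, with random signs, are familiar from the theory of Ryll--Wojtaszczyk polynomials \cite{rw},
and random signs were used in \cite{bbgr} to study the Bergman projection of tubes over cones.
The use of independent factors in Section~\ref{sec-cluster} imitates the Wiener--Pitt phenomenon
of harmonic analysis.

\section{Failure of estimates}
Let $\Omega\subset\cx^n$ be a bounded domain, and let $1\leq p\leq\infty$. We say that $\dbar$ is
{\em solvable in $L^p(\Omega)$} if for each $\dbar$-closed $f\in L^p_{0,1}(\Omega)$ there is a
$u\in L^p(\Omega)$ with $\dbar u=f$. Derivatives are taken in the sense of distributions, and
norms refer to the Euclidean metric and to Lebesgue measure $dV$. For $n\geq 3$ we set
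\begin{equation}\label{eq-pn}
m=n-2,\qquad p_n=\frac{4(n-1)}{n-2}.
\end{equation}
Thus $p\geq p_n$ if and only if $m-mp/4\leq-1$. Our principal result is the following.

\begin{thm}\label{thm-main}
For every $n\geq3$ there is a bounded convex domain $\Omega\subset\cx^n$ with
$\mathcal{C}^\infty$ boundary, strongly convex at all boundary points but one, such that $\dbar$
is not solvable in $L^p(\Omega)$ for any $p$ with $p_n\leq p<\infty$.
\end{thm}

We have $p_3=8$, and $p_n\to4$, so each finite $p>4$ occurs when the dimension is large. By the
positive results quoted in the introduction, the dimension cannot be lowered to $2$, the
exceptional point cannot be removed, and the boundary cannot be made real analytic. We do not know
whether $p_n$ is the smallest possible exponent.

Write $z\cdot z'=\sum z_jz_j'$. The Lie ball is the convex domain
\[ \lie_n=\left\{z\in\cx^n \;\middle|\; \abs{z}^2+\sqrt{\abs{z}^4-\abs{z\cdot z}^2}<1\right\}.\]
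A bounded symmetric domain will always be taken in its standard (Harish-Chandra) realization, in
which it is the unit ball of a norm.

\begin{thm}\label{thm-sym}
(1) If $n\geq3$ and $p_n\leq p\leq\infty$, then $\dbar$ is not solvable in $L^p(\lie_n)$.

(2) Let $D\subset\cx^N$ be a bounded symmetric domain which is not a product of Euclidean balls,
and let $8N<p\leq\infty$. Then there is a $\dbar$-closed $(0,1)$-form $f$, continuous on
$\ol{D}$, for which $\dbar u=f$ has no solution in $L^p(D)$.
\end{thm}

This leads to a complete answer to the question of Henkin and Leiterer:

\begin{cor}
If $D$ is a bounded symmetric domain, then $\dbar$ is solvable in $L^\infty(D)$ if and only if
$D$ is a product of Euclidean balls.
\end{cor}
\begin{proof}
Necessity is contained in Theorem~\ref{thm-sym}. If $D$ is a product of balls, a theorem of
Sergeev and Henkin \cite{sh} gives a constant $C$ such that each $\dbar$-closed $(0,1)$-form $f$
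which is smooth near $\ol{D}$ equals $\dbar u$ on $D$, with
$\norm{u}_{L^\infty(D)}\leq C\norm{f}_{L^\infty(D)}$. For a general bounded $\dbar$-closed $f$,
apply this to mollified dilates of $f$, and take a weak-$*$ limit of the solutions.
\end{proof}

Finally, let $B$ be the open unit ball of a complex Banach space $X$. Let $\mathcal{A}$ be either
the algebra $H^\infty(B)$ of bounded holomorphic functions on $B$, or its subalgebra $A_u(B)$ of
uniformly continuous functions. A character $\varphi$ of $\mathcal{A}$, restricted to $X^*$, is a
point $\pi(\varphi)\in X^{**}$. The {\em cluster value theorem} is said to hold for $\mathcal{A}$
if for each character $\varphi$ and each $F\in\mathcal{A}$, the number $\varphi(F)$ is the limit of
$F$ along some net in $B$ which converges weak-$*$ to $\pi(\varphi)$.

\begin{thm}\label{thm-cluster}
There is a Banach space $X$, isomorphic to $c_0\oplus\ell^1$, for which the cluster value theorem
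fails both for $H^\infty(B)$ and for $A_u(B)$. Moreover, there are a functional $f_1\in X^*$ and
a continuous polynomial $f_2$ on $X$ such that $\inf_B(\abs{f_1}+\abs{f_2})>0$, while
$f_1g_1+f_2g_2=1$ has no solution $g_1,g_2\in H^\infty(B)$.
\end{thm}

\section{Solutions and holomorphic extensions}\label{sec-prelim}
We denote by $c$ and $C$ positive constants whose values may change from line to line. They may
depend on $p$, the dimension and the domain, but not on the parameters $R$, $k$, $j$, $\eps$
introduced below.

\begin{lem}\label{lem-open}
Let $\Omega$ be a bounded domain, and let $\mathcal{B}$ be either $L^p_{0,1}(\Omega)$ or
$\mathcal{C}_{0,1}(\ol{\Omega})$. If $\dbar u=f$ has a solution $u\in L^p(\Omega)$ for each
$\dbar$-closed $f\in\mathcal{B}$, then it has one with
$\norm{u}_{L^p(\Omega)}\leq C\norm{f}_{\mathcal{B}}$.
\end{lem}
\begin{proof}
The space $\{u\in L^p(\Omega)\mid\dbar u\in\mathcal{B}\}$ is complete in the graph norm, and
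$\dbar$ maps it continuously onto the closed subspace of $\dbar$-closed forms in $\mathcal{B}$.
Apply the open mapping theorem.
\end{proof}

Fix a smooth function $\chi:\cx\to[0,1]$, supported in $\{\abs{\tau}<\frac12\}$ and equal to $1$
near $0$, and let
\[ \beta=\frac{\dbar\chi}{\tau}=\dbar\left(\frac{\chi-1}{\tau}\right).\]
This is a smooth $(0,1)$-form on $\cx$, supported in $\{\abs{\tau}<\frac12\}$. Our data will be of
the kind commonly used in extension problems.

\begin{lem}\label{lem-ext}
Let $g$ and $q$ be holomorphic functions on a domain. Then $f=g\cdot q^*\beta$ is $\dbar$-closed.
If $\dbar u=f$, there is a holomorphic function $H$ such that
\begin{equation}\label{eq-ext} g+qH=\chi(q)g-qu.\end{equation}
In particular, $\abs{g+qH}\leq\abs{u}$ where $\frac12\leq\abs{q}\leq1$.
\end{lem}
\begin{proof}
The function $u_0=g\cdot(\chi(q)-1)/q$ is smooth, and $\dbar u_0=f$. Take $H=u_0-u$.
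\end{proof}

The functions $g$ will depend on a finite family $\eps=(\eps_a)$ of signs $\pm1$. We write $\ex$
for the average over all choices of signs, so that
$\ex\abs{\sum\eps_ax_a}^2=\sum\abs{x_a}^2$ for complex numbers $x_a$.

\section{The product model}\label{sec-prod}
Denote the points of $\cx^n=\cx\times\cx^m\times\cx$ by $(\tau,\zeta,v)$, and let $\D$ be the unit
disc. The map
\[ \mathsf{G}(\tau,w)=(\tau,\,w-\tau\ol{w})\]
is a diffeomorphism of the product $\D\times\cx^m$ onto itself. It is holomorphic in $\tau$, and
its real Jacobian is $(1-\abs{\tau}^2)^m$. When $\abs{\tau}=1$, the same formula collapses $\cx^m$
onto a real subspace of dimension $m$. For $\abs{\tau}<1$, the variables $\zeta$ and $w$ will
always be related by $\zeta=w-\tau\ol{w}$.

Consider on $\cx^m$ the real quadratic form
\[ Q_\tau(b)=\abs{b}^2-\Re\left(\ol{\tau}\,b\cdot b\right).\]
Its eigenvalues are $1\pm\abs{\tau}$, each with multiplicity $m$. Therefore
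$Q_\tau(b)\geq(1-\abs{\tau})\abs{b}^2$, and the ellipsoid $E_\tau=\{Q_\tau\leq1\}$ has volume
\begin{equation}\label{eq-vol} \abs{E_\tau}=\frac{\pi^m}{m!}\,(1-\abs{\tau}^2)^{-m/2}.\end{equation}
For $\abs{\tau}<1$ put $\psi(\tau,\zeta)=\frac12Q_\tau(w)$, and for $a\in\cx^m$ introduce the
holomorphic affine function
\[ \ell_a(\tau,\zeta)=\ol{a}\cdot\zeta+\frac{\tau}{2}\,\ol{a}\cdot\ol{a}-\frac12\abs{a}^2.\]
Substituting $\zeta=w-\tau\ol{w}$ and expanding, we find
\begin{equation}\label{eq-support}
\psi(\tau,\zeta)-\Re\ell_a(\tau,\zeta)=\tfrac12Q_\tau(w-a).
\end{equation}
So $\{\abs{\tau}<1,\ \Re v>\psi\}$ is convex, and its supporting hyperplane $\Re v=\Re\ell_a$
touches it over the whole disc $\mathsf{G}(\D\times\{a\})$. We need a version of $\psi$ which is
finite and smooth everywhere.

\begin{lem}\label{lem-psi}
For each $R\geq2$ there is a smooth convex function $\psi_R\geq0$ on $\cx\times\cx^m$ which
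vanishes near the origin, satisfies $\psi_R\leq\psi+2$ for $\abs{\tau}<1$, and also satisfies
\begin{equation}\label{eq-decay}
\Re\ell_a-\psi_R\leq3-\tfrac14\abs{w-a}\qquad\text{for }\abs{\tau}\leq\tfrac12,\ \abs{a}\leq R.
\end{equation}
\end{lem}
\begin{proof}
The function $\phi=\max_{\abs{a}\leq2R}\Re\ell_a$ is convex, nonnegative and globally Lipschitz,
and $\phi(0)=0$. By \eqref{eq-support}, $\phi\leq\psi$ for $\abs{\tau}<1$. Suppose that
$\abs{\tau}\leq\frac12$, $\abs{a}\leq R$ and $\abs{w-a}\geq1$. With $t=\abs{w-a}^{-1}$ and
$a'=a+t(w-a)$, we have $\abs{a'}\leq2R$, and \eqref{eq-support} gives
\[ \phi-\Re\ell_a\geq\Re(\ell_{a'}-\ell_a)=\tfrac12\left(1-(1-t)^2\right)Q_\tau(w-a)
\geq\tfrac14\abs{w-a}.\]
If instead $\abs{w-a}<1$, we still have $\phi-\Re\ell_a\geq0$. Let $\psi_R$ be the convolution of
$\max(\phi-1,0)$ with a nonnegative mollifier. If the support of the mollifier is small enough,
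$\psi_R$ vanishes near $0$ and $\abs{\psi_R-\phi}\leq2$. The assertions follow.
\end{proof}

We now define two convex domains $V_R\subset U_R$ in $\cx^n$ by
\begin{align*}
U_R&=\left\{\Re v>\psi_R(\tau,\zeta)\right\},\\
V_R&=\left\{\Re v>\psi_R(\tau,\zeta)+2,\ \abs{\tau}<1,\ \abs{\zeta}<5R,\ \abs{v}<10R^2\right\}.
\end{align*}

\section{The $\dbar$-equation on $U_R$ and $V_R$}
\subsection{The data}
Let $A$ be the set of points $a\in(\mathbb{Z}+i\mathbb{Z})^m$ with $\abs{a}\leq R$. Its cardinality
$\#A$ is comparable to $R^{2m}$. Given signs $\eps=(\eps_a)_{a\in A}$, set
\[ g_\eps=\left(1+\frac{v}{R^2}\right)^{-2}\sum_{a\in A}\eps_ae^{\ell_a-v},\qquad
f_\eps=g_\eps\cdot\tau^*\beta.\]
Since $\Re v>0$ on $U_R$, the function $g_\eps$ is holomorphic there, and $f_\eps$ is a
$\dbar$-closed multiple of $d\ol{\tau}$.

\begin{lem}\label{lem-upper}
For $1\leq p<\infty$ we have $\norm{f_\eps}^p_{L^p(U_R)}\leq CR^{2m+2}$.
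\end{lem}
\begin{proof}
The function $S(w)=\sum_{a\in A}e^{-\abs{w-a}/4}$ satisfies $S\leq C$ and
$\int S\,dV\leq CR^{2m}$. The form $f_\eps$ vanishes unless $\abs{\tau}\leq\frac12$, and there
\eqref{eq-decay} gives
\[ \abs{f_\eps}\leq C\,S(w)\,e^{\psi_R-\Re v}\left(1+R^{-4}(\Im v)^2\right)^{-1}.\]
The integral of $\abs{f_\eps}^p$ in $v$, over the half plane $\Re v>\psi_R$, is thus at most
$CR^2S(w)$. We integrate in $(\tau,w)$, noting that the Jacobian of $\mathsf{G}$ is at most $1$.
\end{proof}

\subsection{A lower bound for all solutions}
In the next result the solutions may depend on the signs in an arbitrary way.

\begin{prop}\label{prop-lower}
Let $p_n\leq p<\infty$, and for each $\eps$ let $u_\eps$ satisfy $\dbar u_\eps=f_\eps$ on $V_R$.
Then
\[ \ex\norm{u_\eps}^p_{L^p(V_R)}\geq c\,R^{2m+2}\log R.\]
\end{prop}
\begin{proof}
Let $H_\eps$ be given by Lemma~\ref{lem-ext} with $q=\tau$, and put
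$F_\eps=(1+v/R^2)^2(g_\eps+\tau H_\eps)$. This function is holomorphic on $V_R$, and
\begin{equation}\label{eq-F}
F_\eps=\sum_{a\in A}\eps_ae^{\ell_a-v}\ \text{ for }\tau=0,\qquad
\abs{F_\eps}\leq121\abs{u_\eps}\ \text{ for }\abs{\tau}\geq\tfrac12.
\end{equation}
Fix $\rho$ with $\frac12\leq\rho\leq1-R^{-2}$, and consider the set
\[ Y_\rho=\left\{\abs{\tau}=\rho,\ \abs{w}\leq2R,\ \psi+4<\Re v<\psi+6,\ \abs{v}<10R^2\right\}.\]
On $Y_\rho$ we have $\abs{\zeta}\leq4R$, so $Y_\rho\subset V_R$ by Lemma~\ref{lem-psi}. We give
$Y_\rho$ the measure $d\mu=\frac{d\theta}{2\pi}\,dV(w)\,dV(v)$, where $\tau=\rho e^{i\theta}$. Then
$\mu(Y_\rho)\leq CR^{2m+2}$.

Let $T=\{t\in\cx\mid5<\Re t<6,\ \abs{\Im t}<R^2\}$. For $a\in A$, $b\in E_\rho$ and $t\in T$, define
an analytic disc $\Gamma$ by
\[ \gamma(s)=\left(\rho s^2,\ a-\rho s^2\ol{a}+s(b-\rho\ol{b})\right),\qquad
\Gamma(s)=\left(\gamma(s),\ \ell_a(\gamma(s))+t\right).\]
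When $\abs{s}=1$ we have
\[ \gamma(s)=\mathsf{G}(\rho s^2,\,a+sb),\qquad Q_{\rho s^2}(sb)=Q_\rho(b)\leq1.\]
Since $\abs{b}^2\leq(1-\rho)^{-1}\leq R^2$, at such a point $\abs{w}\leq2R$ and
$\abs{\ell_a}\leq5R^2$. Also $\psi-\frac12\leq\Re\ell_a\leq\psi$ there, by \eqref{eq-support}. Hence
$\Gamma$ maps the unit circle into $Y_\rho$. As $V_R$ is convex, $\Gamma$ maps $\ol{\D}$ into $V_R$.

By \eqref{eq-F}, the value of the holomorphic function $e^tF_\eps\circ\Gamma$ at $s=0$ is
\[ c_a(\eps)=\sum_{a'\in A}\eps_{a'}e^{\ell_{a'}(0,a)-\ell_a(0,a)}.\]
This does not depend on $b$ or $t$, and $\ex(\eps_ac_a(\eps))=1$. We write $c_a(\eps)$ as a mean
over the circle $\abs{s}=1$, and integrate over $b\in E_\rho$ and $t\in T$. For fixed $s$, the
substitution $w=a+sb$, $v=\ell_a+t$ preserves volume, and $\tau=\rho s^2$ is uniformly distributed
on its circle. We obtain
\begin{equation}\label{eq-mean}
\abs{E_\rho}\abs{T}\,c_a(\eps)=\int_{Y_\rho}F_\eps\,k_a\,d\mu,
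\end{equation}
where $k_a=e^{v-\ell_a}$ on the set $\{w-a\in E_\tau,\ v-\ell_a\in T\}$, and $k_a=0$ elsewhere.
Note that $k_a$ does not depend on $\eps$, and that
$\int\abs{k_a}^2d\mu\leq e^{12}\abs{E_\rho}\abs{T}$.

Multiply \eqref{eq-mean} by $\eps_a$, sum over $a$, and average over the signs. With
$M=\#A\abs{E_\rho}\abs{T}$, the Cauchy--Schwarz inequality gives
\[ M=\ex\int_{Y_\rho}F_\eps\sum_{a\in A}\eps_ak_a\,d\mu
\leq\left(\ex\int_{Y_\rho}\abs{F_\eps}^2d\mu\right)^{1/2}\left(e^{12}M\right)^{1/2}.\]
In view of \eqref{eq-vol}, it follows that
\[ \ex\int_{Y_\rho}\abs{F_\eps}^2d\mu\geq e^{-12}M\geq c\,R^{2m+2}(1-\rho)^{-m/2}.\]
Since $\mu(Y_\rho)\leq CR^{2m+2}$, H\"older's inequality now yields
\[ \ex\int_{Y_\rho}\abs{F_\eps}^pd\mu\geq c\,R^{2m+2}(1-\rho)^{-mp/4}.\]
Finally, Lebesgue measure in $(\tau,\zeta,v)$ equals $2\pi\rho(1-\rho^2)^m\,d\rho\,d\mu$, the weight
being the Jacobian of $\mathsf{G}$. Using \eqref{eq-F} and the inequality $m-mp/4\leq-1$, we get
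\[ \ex\norm{u_\eps}^p_{L^p(V_R)}\geq c\,R^{2m+2}\int_{1/2}^{1-R^{-2}}(1-\rho)^{m-mp/4}\,d\rho
\geq c\,R^{2m+2}\log R.\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}
\subsection{Construction of the domain}
Write $z=(z',v)$, where $z'=(\tau,\zeta)$. We choose positive numbers $r_j,R_j,\delta_j$
inductively, in this order, and set
\[ \Lambda_j(\tau,\zeta,v)=\left(r_j\tau,\ \frac{r_j\zeta}{R_j},\ \delta_jv\right),\qquad
\Phi_j(\tau,\zeta)=\delta_j\,\psi_{R_j}\left(\frac{\tau}{r_j},\frac{R_j\zeta}{r_j}\right).\]
We start with $r_1=1$ and $\delta_0=1$, and impose the following conditions.
\begin{itemize}
\item For $j\geq2$, $r_j\leq r_{j-1}/2$, and $\Phi_1,\dots,\Phi_{j-1}$ vanish on
$\{\abs{z'}\leq7r_j\}$. This is possible since each $\psi_R$ vanishes near the origin.
\item $\log R_j=e^{1/r_j}$.
\item $\delta_j\leq\delta_{j-1}$, $10R_j^2\delta_j\leq r_j$, and the $\mathcal{C}^j$-norm of $\Phi_j$
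on $\{\abs{z'}\leq7j\}$ is at most $2^{-j}\delta_{j-1}$.
\end{itemize}
Then $\Lambda_j(V_{R_j})\subset\{\abs{z}\leq7r_j\}$. The sum $\Phi=\sum_j\Phi_j$ is smooth and
convex, $\Phi\geq\Phi_j\geq0$ everywhere, and $\Phi\leq\Phi_j+\delta_j$ on $\{\abs{z'}\leq7r_j\}$.

Let $h$ be a smooth convex function on $\mathbb{R}$ which is zero on $(-\infty,0]$ and positive on
$(0,\infty)$. Put $\Theta(t)=\sum_{i\geq1}c_ih(t-49r_i^2)$, with $c_i>0$ so small that the series
converges in $\mathcal{C}^\infty(\mathbb{R})$ and $c_ih(49)\leq2^{-i}\delta_{i-1}$. The function
$\Theta$ is convex, $\Theta(0)=0$, $\Theta'(t)>0$ for $t>0$, and $\Theta\leq\delta_j$ on
$[0,49r_j^2]$. Define
\[ \Omega=\left\{z\in\cx^n\;\middle|\;\Phi(z')+\Theta(\abs{z}^2)-\Re v<0\right\}.\]
The bounds on $\Phi$ and $\Theta$ show that for every $j$,
\begin{equation}\label{eq-sandwich}
\Lambda_j(V_{R_j})\subset\Omega\subset\Lambda_j(U_{R_j}).
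\end{equation}
In particular $\Omega$ is not empty. It is bounded, since $\Theta$ grows at least linearly. Its
defining function is smooth and convex and takes negative values, so it has no critical point on
the boundary. The real Hessian of this function is at least $2\Theta'(\abs{z}^2)$ times the
identity. Thus $\Omega$ is smoothly bounded and convex, and it is strongly convex at each boundary
point other than the origin.

\subsection{Failure of the estimate}
Suppose that $p_n\leq p<\infty$ and that $\dbar$ is solvable in $L^p(\Omega)$. Take $R=R_j$. By
\eqref{eq-sandwich}, the forms $(\Lambda_j^{-1})^*f_\eps$ are defined and $\dbar$-closed on
$\Omega$. As $f_\eps$ is a multiple of $d\ol{\tau}$, their pointwise norms are
$r_j^{-1}\abs{f_\eps}\circ\Lambda_j^{-1}$. We solve the $\dbar$-equation for these forms with the
estimate of Lemma~\ref{lem-open}, and pull the solutions back by $\Lambda_j$. The constant Jacobian
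of $\Lambda_j$ cancels, and we obtain solutions of $\dbar u_\eps=f_\eps$ on $V_{R_j}$ with
\[ \norm{u_\eps}_{L^p(V_{R_j})}\leq Cr_j^{-1}\norm{f_\eps}_{L^p(U_{R_j})}.\]
Lemma~\ref{lem-upper} and Proposition~\ref{prop-lower} now give
$e^{1/r_j}=\log R_j\leq Cr_j^{-p}$. Since $r_j\to0$, this is false for large $j$. This proves
Theorem~\ref{thm-main}.

\section{Proof of Theorem~\ref{thm-sym}}
\subsection{Polar coordinates on $\lie_n$}
Let $q(z)=z\cdot z$. The group $K=S^1\times SO(n)$ acts linearly on $\cx^n$ and preserves $\lie_n$
and $\abs{q}$. Let $d\kappa$ be its Haar probability measure. Set
\[ \xi=(1,i,0,\dots,0),\qquad z_\sigma=\tfrac12(\ol{\xi}+\sigma\xi),\quad0\leq\sigma\leq1.\]
After multiplication by a unimodular scalar, any point of $\cx^n$ has $q\geq0$, and is then of the
form $x+iy$ with real $x\perp y$ and $\abs{x}\geq\abs{y}$. Hence every point can be written as
$\kappa(sz_\sigma)$, with $\kappa\in K$, $s=\abs{x}+\abs{y}$ and $0\leq\sigma\leq1$. At this point
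$\abs{q}=s^2\sigma$, and it lies in $\lie_n$ if and only if $s<1$. We use two standard facts.

\begin{result}[see {\cite[Chapter~X]{fk}}]\label{res-polar}
In these coordinates, Lebesgue measure is a constant multiple of
$s^{2n-1}\sigma(1-\sigma^2)^m\,ds\,d\sigma\,d\kappa$.
\end{result}

\begin{result}[see \cite{loos, fr}]\label{res-retract}
Let $D\subset\cx^N$ be a bounded symmetric domain which is not a product of balls. Then for some
$n\geq3$ there are linear maps $\iota:\cx^n\to\cx^N$ and $P:\cx^N\to\cx^n$ such that
$P\iota=\mathrm{Id}$, $\iota(\lie_n)\subset D$ and $P(D)\subset\lie_n$.
\end{result}

Indeed, $D$ has an irreducible factor of rank at least $2$. The Peirce $2$-space of a tripotent of
rank $2$ in this factor meets $D$ in a Lie ball of dimension at least $3$, and the Peirce
projection onto it is contractive.

\subsection{The data}
Let $\Xi$ be the set of $\eta\in\cx^n$ whose real and imaginary parts are orthonormal, that is,
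$\eta\cdot\eta=0$ and $\abs{\eta}^2=2$. The group $K$ is transitive on $\Xi$. The quotient
$\Xi/S^1$ is a projective quadric of real dimension $2m$, with the invariant distance
$d(\eta,\eta')=\min_t\abs{\eta-e^{it}\eta'}$. For an integer $k\geq8$, let $\Xi_k\subset\Xi$ be a set
of representatives of a maximal $k^{-1/2}$-separated subset of the quadric. Then $\#\Xi_k$ is
comparable to $k^m$. Given signs $\eps=(\eps_\eta)$, we now put
\[ g_\eps(z)=\sum_{\eta\in\Xi_k}\eps_\eta(\eta\cdot z)^k,\qquad f_\eps=g_\eps\cdot q^*\beta.\]

\begin{lem}\label{lem-lieupper}
On $W=\lie_n\cap\{\abs{q}\leq\frac12\}$ we have $\abs{g_\eps}\leq C$, and
$\int_W\abs{g_\eps}^pdV\leq C/k$ for $1\leq p<\infty$.
\end{lem}
\begin{proof}
For $\eta\in\Xi$, put $\alpha=\frac12\eta\cdot\ol{\xi}$ and $\alpha'=\frac12\eta\cdot\xi$, so that
$\eta\cdot z_\sigma=\alpha+\sigma\alpha'$ and $d(\eta,\xi)^2=4(1-\abs{\alpha})$. Since
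$\Re(e^{it}\xi)$ is a real unit vector, Bessel's inequality gives
$\abs{\alpha}+\abs{\alpha'}=\max_t\abs{\eta\cdot\Re(e^{it}\xi)}\leq1$. If $\sigma\leq\frac34$, it
follows that
\[ \abs{\eta\cdot z_\sigma}\leq1-\tfrac14(1-\abs{\alpha})\leq e^{-d(\eta,\xi)^2/16}.\]
For $j\geq1$, any ball of radius $jk^{-1/2}$ in the quadric contains at most $Cj^{2m}$ points of our
separated set. By invariance, we conclude that $\abs{g_\eps(\kappa(sz_\sigma))}\leq Cs^k$ for all
$\kappa\in K$ and $\sigma\leq\frac34$. At the remaining points of $W$ we have $s^2\leq\frac23$, so
that $\abs{g_\eps}\leq Ck^m(2/3)^{k/2}$. Both assertions follow, the second by
Result~\ref{res-polar}.
\end{proof}

\begin{prop}\label{prop-lielower}
For each $\eps$, let $H_\eps$ be any holomorphic function on $\lie_n$. If $1-1/k\leq s<1$ and
$0\leq\sigma\leq1-1/k$, then
\begin{equation}\label{eq-orbit}
\ex\int_K\abs{(g_\eps+qH_\eps)(\kappa(sz_\sigma))}^2d\kappa\geq c\,(1-\sigma)^{-m/2}.
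\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal{H}_l$ be the space of homogeneous polynomials of degree $l$ annihilated by
$\sum\partial^2/\partial z_j^2$. Since $\eta\cdot\eta=0$, we have $g_\eps\in\mathcal{H}_k$. We claim
that $g_\eps$ is orthogonal to $qH_\eps$ on each $K$-orbit in $\lie_n$. The homogeneous expansion of
$qH_\eps$ converges uniformly on the orbit, and by the circle action only its term of degree $k$
needs to be considered. This term lies in
$q\mathcal{H}_{k-2}\oplus q^2\mathcal{H}_{k-4}\oplus\cdots$. For $n\geq3$ the $\mathcal{H}_l$ are
pairwise inequivalent irreducible representations of $SO(n)$, so the claim follows from Schur's
lemma. Consequently, the left side of \eqref{eq-orbit} is at least
\begin{equation}\label{eq-sq}
\ex\int_K\abs{g_\eps(\kappa(sz_\sigma))}^2d\kappa
=\#\Xi_k\cdot s^{2k}\int_{\Xi/S^1}\abs{\eta\cdot z_\sigma}^{2k}\,d\eta,
\end{equation}
where $d\eta$ is the invariant probability measure.

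Identify $\cx^m$ with $\{0\}\times\cx^m\subset\cx^n$. A chart on the quadric is given by
\[ \eta=\lambda\left(\xi+2iy+(y\cdot y)\ol{\xi}\right),\qquad
\lambda=\left(1+2\abs{y}^2+\abs{y\cdot y}^2\right)^{-1/2},\quad y\in\cx^m.\]
In this chart $\eta\cdot z_\sigma=\lambda(1+\sigma\,y\cdot y)$. For $\abs{y}\leq1$ we have
$d\eta\geq c\,dV(y)$, and
\[ 1-\abs{\eta\cdot z_\sigma}^2=\lambda^2\left(2Q_\sigma(y)+(1-\sigma^2)\abs{y\cdot y}^2\right)
\leq4Q_\sigma(y).\]
Since $1-\sigma\geq1/k$, the ellipsoid $\{Q_\sigma\leq1/(8k)\}$ lies in $\{\abs{y}\leq1\}$, and on it
$\abs{\eta\cdot z_\sigma}^{2k}\geq\frac12$. By \eqref{eq-vol}, its volume is at least
$ck^{-m}(1-\sigma)^{-m/2}$. Inserting this in \eqref{eq-sq}, we get \eqref{eq-orbit}.
\end{proof}

\subsection{Conclusion of the proof}
Suppose that $p_n\leq p<\infty$ and that $\dbar$ is solvable in $L^p(\lie_n)$. By
Lemmas~\ref{lem-open} and \ref{lem-lieupper}, there are solutions of $\dbar u_\eps=f_\eps$ with
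$\norm{u_\eps}^p_{L^p(\lie_n)}\leq C/k$. Where $s\geq1-1/k$ and $\sigma\geq\frac34$ we have
$\abs{q}\geq\frac12$, and hence $\abs{u_\eps}\geq\abs{g_\eps+qH_\eps}$, with $H_\eps$ as in
Lemma~\ref{lem-ext}. Proposition~\ref{prop-lielower}, H\"older's inequality and
Result~\ref{res-polar} then give
\[ \ex\norm{u_\eps}^p_{L^p(\lie_n)}\geq\frac{c}{k}\int_{3/4}^{1-1/k}(1-\sigma)^{m-mp/4}\,d\sigma
\geq\frac{c}{k}\log\frac{k}{4}.\]
For large $k$ this is a contradiction. This proves part (1) for finite $p$. The case $p=\infty$ is
contained in part (2), since $\lie_n$ is irreducible of rank $2$.

For part (2), let $\iota$ and $P$ be as in Result~\ref{res-retract}. The forms $P^*f_\eps$ are
$\dbar$-closed and smooth on $\ol{D}$, and $\abs{P^*f_\eps}\leq C$ by Lemma~\ref{lem-lieupper}. If the
assertion were false, Lemma~\ref{lem-open} would give solutions of $\dbar u_\eps=P^*f_\eps$ with
$\norm{u_\eps}_{L^p(D)}\leq C$. Apply Lemma~\ref{lem-ext} to $g_\eps\circ P$ and $q\circ P$, and
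denote the holomorphic function \eqref{eq-ext} by $F_\eps$. The right side of \eqref{eq-ext} and
Lemma~\ref{lem-lieupper} show that $\norm{F_\eps}_{L^p(D)}\leq C$. The left side shows that
Proposition~\ref{prop-lielower} applies to $F_\eps\circ\iota$.

Take $s=\sigma=1-1/k$. The points $\iota(\kappa(sz_\sigma))$ belong to $s\ol{D}$, so their distance
to the boundary of $D$ is at least $c/k$. By the mean value inequality,
$\abs{F_\eps}\leq Ck^{2N/p}$ at these points. Now \eqref{eq-orbit} gives
$k^{1/4}\leq k^{m/4}\leq Ck^{2N/p}$. Since $p>8N$, this fails for large $k$, and
Theorem~\ref{thm-sym} follows.

\section{Proof of Theorem~\ref{thm-cluster}}\label{sec-cluster}
Here the product is a polydisc and the map is monomial. Define a norm on $\cx^3$ by
\[ \nu(\tau,x,y)=\max\left\{\abs{\tau},\ \abs{x},\ \abs{y},\
\frac{1}{\sqrt2}\norm{\begin{pmatrix}\tau&x\\x&-y\end{pmatrix}}\right\},\]
where the matrix is given its operator norm. The factorization
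\[ \begin{pmatrix}s^2&s\lambda\\s\lambda&-\lambda^2\end{pmatrix}
=\begin{pmatrix}s&0\\0&\lambda\end{pmatrix}\begin{pmatrix}1&1\\1&-1\end{pmatrix}
\begin{pmatrix}s&0\\0&\lambda\end{pmatrix}\]
shows that
\begin{equation}\label{eq-mono}
\nu(s^2,s\lambda,\lambda^2)<1\qquad\text{for }s,\lambda\in\D.
\end{equation}
If $\tau=0$ and $\abs{x}=\abs{y}=1$, the matrix has norm $(1+\sqrt5)/2>\sqrt2$, so that $\nu>1$. By
compactness, there are $\delta>0$ and an integer $M\geq1$ such that
\begin{equation}\label{eq-small}
\abs{xy}^M\leq\tfrac13\qquad\text{whenever }\nu(\tau,x,y)\leq1\text{ and }\abs{\tau}\leq\delta.
\end{equation}

Let $X$ be the space of all $(\tau,x,y,t)\in\cx\times c_0\times c_0\times\ell^1$, with the norm
\[ \max\left\{\sup_i\nu(\tau,x_i,y_i),\ \sum_j\abs{t_j}\right\}.\]
It is isomorphic to $c_0\oplus\ell^1$. Divide the positive integers into consecutive blocks
$I_1,I_2,\dots$ of length $M$, and define a continuous homogeneous polynomial on $X$ by
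\[ F(\tau,x,y,t)=\sum_{j=1}^\infty t_j\prod_{i\in I_j}x_iy_i.\]
By \eqref{eq-small},
\begin{equation}\label{eq-third}
\abs{F}\leq\tfrac13\qquad\text{on }B\cap\{\abs{\tau}\leq\delta\}.
\end{equation}

We claim that for each integer $J\geq1$ and each $H\in H^\infty(B)$,
\begin{equation}\label{eq-dist}
\sup_B\abs{F^J+\tau H}\geq\frac{J!}{J^J}\geq e^{-J}.
\end{equation}
Fix $0<r<1$, and map the point $(s,\lambda)$ of the polydisc $\D\times\D^{MJ}$ to the point of $X$
given by
\[ \tau=s^2,\qquad x_i=s\lambda_i,\quad y_i=\lambda_i^2\quad(i\leq MJ),\qquad
t_j=\frac{r}{J}\quad(j\leq J),\]
all other coordinates being zero. By \eqref{eq-mono}, the image lies in $B$. We pull back
$F^J+\tau H$ to the polydisc, and compute the Taylor coefficient of the monomial
$s^{MJ}\prod_{i\leq MJ}\lambda_i^3$. The pullback of $F$ is
$\frac{r}{J}\sum_{j\leq J}s^M\prod_{i\in I_j}\lambda_i^3$, so $F^J$ contributes $J!\,(r/J)^J$. To
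find the contribution of $\tau H$, expand it, with $t$ fixed, in powers of the finitely many
variables $\tau,x_i,y_i$ involved. A term whose pullback is odd in every $\lambda_i$ must contain
every $x_i$. It also contains $\tau$, so its degree in $s$ is at least $MJ+2$. Thus $\tau H$
contributes nothing. Cauchy's inequality gives \eqref{eq-dist} when we let $r\to1$.

By \eqref{eq-dist}, the class of $F$ in the quotient of $H^\infty(B)$ by the closed ideal generated
by $\tau$ has spectral radius at least $1/e$. Hence $H^\infty(B)$ has a character $\varphi$ with
\[ \varphi(\tau)=0,\qquad\abs{\varphi(F)}\geq\frac1e>\frac13.\]
Along any net in $B$ which converges weak-$*$ to $\pi(\varphi)$ we have $\tau\to0$, and therefore
$\limsup\abs{F}\leq\frac13$ by \eqref{eq-third}. So the cluster value theorem fails for
$H^\infty(B)$. Since $F\in A_u(B)$, the restriction of $\varphi$ shows that it fails for $A_u(B)$ as
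well. Finally, let $f_1=\tau$ and $f_2=F-\varphi(F)$. By \eqref{eq-third}, we have
$\abs{f_1}+\abs{f_2}\geq\min\{\delta,\frac1e-\frac13\}$ on $B$. Both functions lie in the kernel of
$\varphi$, so they generate a proper ideal. This completes the proof.

\bigskip
\noindent
{\bf Remarks:} The exponent $p_n$ comes from a balance between two powers of the distance $1-\rho$
to the boundary of the disc factor. The collapse forces solutions to have size at least
$(1-\rho)^{-m/4}$ in the mean square, and the Jacobian contributes $(1-\rho)^m$. Our examples give no
information for $2<p<p_n$. In particular, we do not know whether $\dbar$ is solvable in $L^4$ on every
bounded convex domain.

The proof of Theorem~\ref{thm-cluster} uses arbitrarily many independent factors over the same disc.
It does not decide the corona problem for any convex domain of finite dimension.

\end{document}
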